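# Stably rational classifying spaces need not have trivial motives

Claude

*Autonomous unpublished manuscript*

## Abstract.

For every prime $p$ there is a finite $p$-group whose field of invariants over $\mathbb C$ is rational, but whose classifying stack does not have class 1 in the Grothendieck ring of stacks. For $p=2$ we give such a group of order $2^{10}$. There are also $p$-groups with rational invariants and class 1 for which the Chow Künneth property fails. These examples answer a question of Totaro. We also show that the Chow Künneth property fails for $PGL_n$ whenever $n$ is divisible by the cube of a prime.

## Introduction

This paper compares the birational geometry of the classifying space of a finite group with its motive. We work over $\mathbb C$ throughout. A finite group $G$ is said to have *rational invariants* if $\mathbb C(V)^G$ is purely transcendental for some faithful representation $V$. Totaro [15] singles out six properties that $G$ may have.

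- (a) $BG$ is stably rational, that is, $V/G$ is stably rational for faithful $V$.
- (b) The birational motive of $BG$ is that of a point.
- (c) The class $\{BG\}$ in the Grothendieck ring of stacks is 1.
- (d) The map $CH^*BG\to CH^*BG_F$ is onto for every finitely generated field $F/\mathbb C$ (the weak Chow Künneth property).
- (e) The map $CH^*BG\otimes CH_*Y\to CH_*(BG\times Y)$ is an isomorphism for every separated $Y$ of finite type (the Chow Künneth property).
- (f) The motive of $BG$ is mixed Tate.

The implications (a) $\Rightarrow$ (b) and (f) $\Rightarrow$ (e) $\Rightarrow$ (d) $\Rightarrow$ (b) hold, and Totaro asks whether all six properties are equivalent. Our main result (Corollary 15) is that they are not. Among $p$-groups, for any $p$, (a) does not imply (c), and (a) and (c) together do not imply (d). We also show that (d) fails for $PGL_8$, and more generally for $PGL_n$ when $p^3$ divides $n$ (Theorem 14).

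Ekedahl [5] showed that (c) fails when the unramified Brauer group of $V/G$ is non-zero, and Scavia [14] obtained further failures from unramified cohomology of degree three. Totaro [15] showed that non-trivial unramified cohomology rules out (d). All of these obstructions rule out (a) as well. The closest earlier work is Scavia's example [13], over a field with a biquadratic extension, of a finite étale group scheme $A$ with $BA$ stably rational and $\{BA\}\ne1$. That example depends on the Galois group of the ground field, and to our knowledge there has been none over an algebraically closed field. We borrow its use of a bicyclic cover, with the classifying space of an auxiliary group in place of the ground field.

The method is that of Leary [7], who credits the construction to Kropholler and Huebschmann. He enlarges a central cyclic subgroup of a finite group to a circle. Different finite groups are then kernels of characters of one Lie group, and their classifying spaces are circle bundles over a common base. We use this construction, and also a version in which the circle is replaced by a torus whose coordinates are permuted. Our finite groups are cut out of the resulting Lie group by an isogeny onto a second such torus. The field of invariants does not detect the difference between the two tori, but the class $\{BG\}$ does.

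The first section sets up the method. The second defines the groups and finds the Brauer classes that we need. The third contains the main results.

## Method.

Let $\mathcal K$ be the Grothendieck ring of algebraic stacks of finite type with affine stabilizers [4], and let $\mathbb L$ be the class of the affine line. Classes are additive over stratifications, and a vector bundle of rank $d$ has $\mathbb L^d$ times the class of its base. The ring $\mathcal K$ is an algebra over
$$\Lambda=\mathbb Z[\mathbb L^{-1},\mathbb L,(\mathbb L^n-1)^{-1}:n\ge1].$$
A $\mathbb G_m$-torsor has $\mathbb L-1$ times the class of its base, and the projective bundle of a vector bundle of rank $d$ has $1+\dots+\mathbb L^{d-1}$ times the class of its base.

We begin with the central form of the construction. The identity is familiar from Ekedahl's work [5].

**Lemma 1.** *Let $V$ be a $d$-dimensional representation of a finite group $G$, and let $Z$ be a central subgroup acting faithfully by scalars. Then*
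$$(1+\mathbb L+\dots+\mathbb L^{d-1})\{BG\}=\{[\mathbb P(V)/(G/Z)]\}.$$

**Proof.** Let $\widetilde G$ be the central product of $G$ and $\mathbb G_m$ over $Z$. Then $BG\to B\widetilde G$ is a torsor under $\mathbb G_m/Z\cong\mathbb G_m$. The representation extends to $\widetilde G$, and $[(V\setminus0)/\widetilde G]=[\mathbb P(V)/(G/Z)]$. So both sides equal $(\mathbb L^d-1)\{B\widetilde G\}$. $\bullet$

For the non-central form we need the classes of tori with permuted coordinates. Let $K$ be a finite group and $\mathcal B(K)$ its Burnside ring. The *mark* of a $K$-set at a subgroup $J$ is its number of $J$-fixed points. Marks are ring homomorphisms, and together they are injective on $\mathcal B(K)\otimes\Lambda$. Given a surjection of finite groups $G\to K$, let
$$b_G:\mathcal B(K)\otimes\Lambda\to\mathcal K$$
be the $\Lambda$-linear map sending a $K$-set $X$ to $\{[X/G]\}$. In particular $b_K(K/J)=\{BJ\}$. The next lemma is a version of a formula of Rökaeus [10].

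**Lemma 2.** *For each $K$-set $\Omega$ with $d$ elements there is an element $t_\Omega\in\mathcal B(K)[\mathbb L]$ with the following properties.*

1. *$t_\Omega=\mathbb L^d-[\Omega]\,\mathbb L^{d-1}+{}$terms of lower degree.*
2. *The mark of $t_\Omega$ at $J$ is $\prod_O(\mathbb L^{|O|}-1)$, where $O$ runs over the $J$-orbits in $\Omega$. Moreover $t_\Omega$ is a unit of $\mathcal B(K)\otimes\Lambda$.*
3. *Let $G\to K$ be a surjection of finite groups. Suppose that $G$ acts linearly on $\mathbb A^\Omega$, permuting the axes as $K$ permutes $\Omega$. Then $\{[(X\times\mathbb G_m^\Omega)/G]\}=b_G(X\cdot t_\Omega)$ for every finite $K$-set $X$.*

**Proof.** Define $t_\Omega$ by induction on $d$, for all $K$ at once, by the equation
$$\sum_I \mathrm{Ind}_{K_I}^K\,t_I=\mathbb L^d .$$
Here $I$ runs over representatives of the orbits of $K$ on the subsets of $\Omega$, and $K_I$ is the stabilizer of $I$. The subsets with $d-1$ elements correspond to the points of $\Omega$, which gives (1).

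The mark at $J$ of the left side is the sum of the marks of the $t_I$ over all $J$-stable subsets $I$. The formula in (2) therefore follows by induction from
$$\sum_{I\ J\text{-stable}}\ \prod_{O\subseteq I}(\mathbb L^{|O|}-1)=\mathbb L^d.$$
The determinant of multiplication by $t_\Omega$ on the free $\Lambda$-module $\mathcal B(K)\otimes\Lambda$ is a product of marks. It is thus a unit, and so is $t_\Omega$.

For (3), stratify $\mathbb A^\Omega$ by the supports of vectors, and let $G_I$ be the inverse image of $K_I$. This gives
$$\mathbb L^d\,b_G(X)=\sum_I\{[(X\times\mathbb G_m^I)/G_I]\}.$$
By induction, the term for $I\neq\Omega$ is $b_{G_I}(X\cdot t_I)=b_G(X\cdot\mathrm{Ind}_{K_I}^Kt_I)$. The defining equation identifies the remaining term. $\bullet$

Now let $\Omega$ and $\Omega'$ be finite $K$-sets, and let $\varphi:\mathbb G_m^\Omega\to\mathbb G_m^{\Omega'}$ be a $K$-equivariant isogeny. Put
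$$A=\ker\varphi,\qquad G=A\rtimes K,\qquad \widetilde G=\mathbb G_m^\Omega\rtimes K.$$
Then $BG$ is a bundle over $B\widetilde G$ with fibre $\mathbb G_m^{\Omega'}$. The monomial representation $\mathbb A^\Omega$ of $\widetilde G$ restricts to $G$.

**Proposition 3.** *If $U$ is a faithful representation of $K$, then $U\oplus\mathbb A^\Omega$ is faithful for $G$, and $\mathbb C(U\oplus\mathbb A^\Omega)^G$ is purely transcendental over $\mathbb C(U)^K$. Moreover*
$$\{BG\}=b_K(t_{\Omega'}/t_\Omega).$$

**Proof.** Faithfulness is clear. The group $A$ acts freely on $\mathbb G_m^\Omega$ with quotient $\mathbb G_m^{\Omega'}$. So for every $K$-variety $X$,
$$[(X\times\mathbb G_m^\Omega)/G]=[(X\times\mathbb G_m^{\Omega'})/K].$$
Taking $X=U$ gives $\mathbb C(U\oplus\mathbb A^\Omega)^G=\mathbb C(U\oplus\mathbb A^{\Omega'})^K$. This is the function field of a vector bundle over an open subset of $U/K$, which proves the claim about fields.

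Taking $X$ finite and using Lemma 2 gives $b_G(x\,t_\Omega)=b_K(x\,t_{\Omega'})$ for all $x\in\mathcal B(K)\otimes\Lambda$. Put $x=t_\Omega^{-1}$. $\bullet$

**Corollary 4.** *The wreath product $\mu_m^\Omega\rtimes K$ has the same class as $K$. It has rational invariants if $K$ does.*

**Proof.** Take $\Omega'=\Omega$, and let $\varphi$ be the $m$-th power map. $\bullet$

When $\Omega$ is a point, this covers the direct product with a cyclic group.

For a linear algebraic group $C$, write $B_0(C)$ for the unramified Brauer group of $\mathbb C(W)^C$, where $W$ is a generically free representation. It does not depend on $W$. For finite $C$ it is the group of classes in $H^2(C,\mathbb C^\times)$ that vanish on every abelian subgroup [1].

Fix a prime $p$. We use the following results of Ekedahl ([4] and [5, Theorem 5.1]; see also [8]). The ring $\mathcal K$ maps to the completion of $K_0(\mathrm{Var})[\mathbb L^{-1}]$ with respect to dimension. On this completion there are continuous additive maps $h^k$ to $\mathbb Z$ such that, for $X$ smooth and projective, $h^k(\{X\}\mathbb L^{-j})$ is the $p$-rank of the torsion subgroup of $H^{k+2j}(X;\mathbb Z)$. For a finite group $J$,
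$$h^k\{BJ\}=0\quad(k\ge-1),\qquad h^{-2}\{BJ\}=\text{the $p$-rank of }B_0(J).$$
Let $r$ be the additive function on $K$-sets for which $r(K/J)$ is the $p$-rank of $B_0(J)$.

**Corollary 5.** *In the situation of Proposition 3,*
$$h^{-4}\{BG\}=h^{-4}\{BK\}+r(\Omega)-r(\Omega').$$

**Proof.** By Lemma 2(1) there is an expansion
$$t_{\Omega'}/t_\Omega=1+([\Omega]-[\Omega'])\mathbb L^{-1}+\sum_{j\ge2}x_j\mathbb L^{-j},\qquad x_j\in\mathcal B(K).$$
Since $\mathcal B(K)$ has finite rank, $b_K$ may be applied term by term in the completion. Now $h^{-4}(y\mathbb L^{-j})=h^{2j-4}(y)$, so the terms with $j\geq2$ contribute nothing. $\bullet$

Our last tool concerns Chow groups, which we take in the equivariant sense of [3]. Write $\mathrm{Ch}^*$ for Chow groups modulo $p$. Totaro [15, Theorem 2.1 and Corollary 2.2] proves the following. If $Y$ is a smooth variety and $\mathrm{Ch}^*Y\to\mathrm{Ch}^*Y_F$ is onto for all finitely generated $F/\mathbb C$, then the unramified cohomology of $\mathbb C(Y)$ modulo $p$ is trivial. In particular, the unramified Brauer group of $\mathbb C(Y)$ has no $p$-torsion.

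The proof below uses Quillen's device [9] of letting a subgroup act on $GL(V)/G$. Hemminger [6] relates Chow rings of centralizers to Lannes's $T$-functor in a similar spirit.

**Lemma 6.** *Let $E$ be an elementary abelian $p$-subgroup of a linear algebraic group $G$, with centralizer $C$. If $B_0(C)$ has an element of order $p$, then (d) fails for $G$.*

**Proof.** Choose an embedding $G\subseteq GL(V)$, and let $E$ act on $X=GL(V)/G$ by left multiplication. Let $M$ be the centralizer of $E$ in $GL(V)$, a product of general linear groups.

For $x\in X^E$, the map $\mathfrak{gl}(V)\to T_xX$ is an $E$-equivariant surjection, so it is onto on $E$-invariants. Hence every $M$-orbit in $X^E$ is open. In particular $Y=M/C$ is a connected component of the smooth variety $X^E$. As $M$ is open in a representation of $C$, the unramified Brauer group of $\mathbb C(Y)$ is $B_0(C)$.

The stack $B\mu_p$ is a $\mathbb G_m$-torsor over $B\mathbb G_m$ whose Chern class is divisible by $p$. The Gysin sequence therefore gives
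$$\mathrm{Ch}^*(S\times BE)=\mathrm{Ch}^*(S)[u_1,\dots,u_s]$$
for every smooth quotient stack $S$, where $s$ is the rank of $E$. For each field $F/\mathbb C$, consider the maps
$$\mathrm{Ch}^*(BG_F)[u_1,\dots,u_s]\longrightarrow\mathrm{Ch}^*_E(X_F)\longrightarrow\mathrm{Ch}^*(Y_F)[u_1,\dots,u_s].$$
The first is onto, because $[X/E]=[GL(V)/(E\times G)]$ is open in a vector bundle over $BE\times BG$.

Let $R$ be obtained from $\mathbb F_p[u_1,\dots,u_s]$ by inverting the non-zero linear forms. By the self-intersection formula, the image of the second map contains all multiples of the equivariant Euler class of the normal bundle of $Y$. No weight of $E$ on that bundle is trivial. So its Euler class is a product of non-zero linear forms plus a nilpotent element, and becomes a unit over $R$. Thus
$$\mathrm{Ch}^*(BG_F)\otimes_{\mathbb F_p} R\longrightarrow\mathrm{Ch}^*(Y_F)\otimes_{\mathbb F_p} R$$
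is onto, naturally in $F$.

If (d) held for $G$, then $\mathrm{Ch}^*Y\otimes R\to\mathrm{Ch}^*Y_F\otimes R$ would be onto for all finitely generated $F$. So would $\mathrm{Ch}^*Y\to\mathrm{Ch}^*Y_F$, contrary to Totaro's theorem. $\bullet$

## The groups.

Let $Q=C_p\times C_p$, and let $Q_0,\dots,Q_p$ be its subgroups of order $p$.

**Lemma 7.** *Let $\Omega_Q=\coprod_i Q/Q_i$, and let $\Omega'_Q$ be the union of a free $Q$-orbit and $p$ fixed points. There is a $Q$-equivariant isogeny $\mathbb G_m^{\Omega_Q}\to\mathbb G_m^{\Omega'_Q}$ whose kernel is a $p$-group. For $p=2$ the kernel has order 8.*

**Proof.** Let $v_1,\dots,v_p$ be the standard basis of $\mathbb Z^p$, and put $v_0=0$. Define a map of cocharacter lattices by
$$f:\bigoplus_i\mathbb Z[Q/Q_i]\longrightarrow\mathbb Z[Q]\oplus\mathbb Z^p,\qquad gQ_i\longmapsto\Big(\sum_{q\in gQ_i}q,\ v_i\Big).$$
Both lattices have rank $p(p+1)$. It suffices to show that $f$ is injective over every algebraically closed field of characteristic other than $p$, for then its cokernel is a finite $p$-group.

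Over such a field, each non-trivial character of $Q$ occurs once in the source. It lies in a single summand, which embeds in the group algebra. The fixed subspace has a basis whose images are the vectors $(\sum_{q\in Q}q,\ pv_i)$, and these are independent. So $f$ is injective.

For $p=2$, eliminating generators presents the cokernel as $\langle x,y\mid 2x+2y=2x-2y=0\rangle$, which has order 8. $\bullet$

There are $p$-groups with non-zero $B_0$ for every $p$, by Saltman [11]. Let $P$ be one of least order. It is not cyclic, so we may choose a surjection $P\to Q$. Let $P_*$ be its kernel and $P_i$ the inverse image of $Q_i$.

Embed $P$ in a Sylow $p$-subgroup $W$ of the symmetric group of degree $|P|$. The group $W$ is built from the trivial group by repeatedly forming wreath products as in Corollary 4. So it has rational invariants, and $\{BW\}=1$.

**Definition.** Inflate the map $f$ of Lemma 7 to $P$ and induce it to $W$. This gives a $W$-equivariant isogeny $\mathbb G_m^\Omega\to\mathbb G_m^{\Omega'}$ whose kernel $A$ is a $p$-group, where
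$$\Omega=\coprod_{i=0}^pW/P_i,\qquad\Omega'=W/P_*\ \sqcup\ (p\text{ copies of }W/P).$$
Define the finite $p$-groups
$$G(p)=A\rtimes W,\qquad G'(p)=\mu_p^{\,W/P}\rtimes W.$$

These groups are very large, so we also construct small examples for $p=2$. Let
$$\Gamma=\langle c,\sigma,\tau\mid c^8=\sigma^2=\tau^2=[\sigma,\tau]=1,\ \sigma c\sigma=c^{-1},\ \tau c\tau=c^5\rangle$$
be the holomorph of $C_8$. Write $D_{2m}$ for the dihedral group of order $2m$, so that $\langle c,\sigma\rangle=D_{16}$. Put
$$\Delta=(\langle e_1\rangle\times\langle e_2\rangle)\rtimes\Gamma,$$
where $e_1$ and $e_2$ have order two, are exchanged by $\sigma$, and commute with $c$ and $\tau$. This is a wreath product as in Corollary 4, of order $2^7$.

The subgroup $\Delta_*=\langle e_1e_2\rangle\times D_{16}$ is normal in $\Delta$ with quotient $C_2\times C_2$. The three subgroups of index two that contain it are
$$\Delta_0=\langle e_1e_2\rangle\times\Gamma,\qquad
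\Delta_1=\langle e_1,e_2\rangle\rtimes D_{16},\qquad
H=\langle c\rangle\rtimes\langle\sigma,e_1\tau\rangle.$$
Identify $\Delta/\Delta_*$ with $Q$, and let $A_0$ be the kernel of the isogeny of Lemma 7. Define
$$G_0=A_0\rtimes\Delta,\qquad G_0'=\mu_2^{\,\Delta/H}\rtimes\Delta.$$
These groups have orders $2^{10}$ and $2^9$.

The groups of order 64 with non-zero $B_0$ were found in [2]. For $H$ there is a short direct argument.

**Proposition 8.** *$B_0(H)\ne0$.*

**Proof.** The group $D=\langle\sigma,e_1\tau\rangle$ is dihedral of order 8. Its action on $\langle c\rangle$ gives a surjection $q\mapsto\bar q$ onto $(\mathbb Z/8)^\times$, with kernel the centre of $D$. Put $\epsilon(q)=1$ if $\bar q=\pm1$, and $\epsilon(q)=-1$ otherwise. Form the central extension
$$\widetilde H=(\mathbb C^\times\times\mathbb Z/8)\rtimes D,\qquad q\cdot(t,j)=(t\,\epsilon(q)^j,\ \bar qj),$$
of $H$ by $\mathbb C^\times$.

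The commutators of $(1,1)$ with elements of $D$ include $(-1,4)$ and $(1,6)$. So the derived subgroup contains $(-1,4)(1,6)^{-2}=(-1,0)$, and the extension does not split.

An abelian subgroup of $D$ has image of order at most two in $(\mathbb Z/8)^\times$. Hence each abelian subgroup of $H$ lies in some $\langle c\rangle\rtimes D_q$, where $D_q$ is the inverse image of $\{1,\bar q\}$. Choose an eighth root of unity $\lambda$ with $\lambda^{\bar q-1}=\epsilon(q)$. For $\bar q=3,5,7$ one may take $\lambda$ of order $4,8,1$ respectively. The character $(t,j)\mapsto t\lambda^j$ is then $D_q$-invariant, and it splits the extension over $\langle c\rangle\rtimes D_q$. $\bullet$

Finally we need a centralizer in $PGL_n$. For $n=p^3$, the Brauer class below is essentially one found by Saltman [12].

**Proposition 9.** *If $p^3$ divides $n$, then $PGL_n$ has an elementary abelian $p$-subgroup whose centralizer $C$ has an element of order $p$ in $B_0(C)$.*

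**Proof.** Write $n=p^3m$ and $T=(\mathbb Z/p)^3$. Decompose $\mathbb C^n=\bigoplus_{a\in T}V_a$ with each $V_a=\mathbb C^m$. Let the character group $E$ of $T$ act on $V_a$ through evaluation at $a$. This embeds $E$ in $PGL_n$.

A matrix centralizes $E$ projectively if and only if it permutes the $V_a$ by a translation of $T$. Thus
$$C=\widetilde C/\mathbb G_m,\qquad \widetilde C=GL_m^{\,T}\rtimes T.$$
Let $U$ be a generically free representation of $C$, and put $F=\mathbb C(U)^C$. Let $\alpha\in\mathrm{Br}(F)$ be the obstruction to lifting the generic $C$-torsor to $\widetilde C$.

We have $d\alpha=0$ if and only if some non-empty open substack of $[U/\widetilde C]$ carries a line bundle on which the scalars act with weight $d$. Such a bundle extends to the smooth stack $[U/\widetilde C]$, where it is given by a character of $\widetilde C$. Every character of $\widetilde C$ restricts on $GL_m^{\,T}$ to a power of the product of the determinants. So $\alpha$ has order exactly $n$, and $\beta=p^2m\alpha$ has order $p$.

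Suppose that $\beta$ has non-zero residue at a discrete valuation of $F$ trivial on $\mathbb C$, with residue field $\kappa$. The residue is a character of the absolute Galois group of $\kappa$. Choose an element on which it is non-zero, and let $\kappa'$ be the fixed field of that element. Then $\beta$ is non-zero over $\kappa'((t))$.

The absolute Galois group of $\kappa'((t))$ is topologically generated by two elements. Over this field the generic torsor therefore reduces to the inverse image in $C$ of a subgroup $T'\le T$ of order $p^2$. The corresponding subgroup of $\widetilde C$ has a character of weight $p^2m$, namely the determinant on $\bigoplus_{a\in T'}V_a$. So $\beta$ vanishes over $\kappa'((t))$, a contradiction. $\bullet$

## Motives.

**Theorem 10.** *For every prime $p$, the group $G(p)$ has rational invariants and $\{BG(p)\}\neq1$.*

**Proof.** The first claim follows from Proposition 3, since $W$ has rational invariants. By the minimality of $P$, the groups $B_0(P_i)$ and $B_0(P_*)$ vanish. As $\{BW\}=1$, Corollary 5 gives
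$$h^{-4}\{BG(p)\}=-p\cdot\mathrm{rank}\,B_0(P)\ne0,$$
whereas $h^{-4}(1)=0$. $\bullet$

To treat $G_0$ we must find the class of $B\Gamma$. Lemma 1 will reduce this to group actions on curves and surfaces.

**Lemma 11.** *Let $J$ be a subgroup of $D_8\times C_2$ acting faithfully on $X$.*

1. *If $X=\mathbb P^1$, then $\{[X/J]\}=\mathbb L+1$.*
2. *If $X=\mathbb P^1\times\mathbb P^1$, then $\{[X/J]\}=\mathbb L^2+\rho\mathbb L+1$, where $\rho=2$ if $J$ preserves each ruling and $\rho=1$ otherwise.*

**Proof.** Every subgroup of $J$ is abelian or isomorphic to $D_8$ or $D_8\times C_2$. So its classifying stack has class 1, by Corollary 4.

We first show that the stack $[X/J]$ and the variety $X/J$ have the same class. They agree over the free locus, and the preceding remark deals with any finite set of points. What remains, when $X$ is a surface, is a union of smooth curves $Y\subseteq X/J$ over which the stabilizer is a cyclic group $\mu_m$ acting faithfully on the normal line. Let $\mathcal Y$ be the substack over $Y$. The complement of the zero section in its normal bundle is a $\mathbb G_m$-torsor over $\mathcal Y$, and also a $\mathbb G_m/\mu_m$-torsor over $Y$. Hence $\{\mathcal Y\}=\{Y\}$.

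In case (1) we have $X/J\cong\mathbb P^1$. In case (2), $X/J$ is a rational surface with quotient singularities. Its minimal resolution is a smooth projective rational surface, and the exceptional fibres are trees of rational curves. It follows that $\{X/J\}=\mathbb L^2+\rho\mathbb L+1$, where $\rho=b_2(X/J)=\dim H^2(X;\mathbb Q)^J$. $\bullet$

**Proposition 12.** *The group $\Gamma$ has rational invariants, and $\{B\Gamma\}=\{BD_{16}\}=1$.*

**Proof.** For $D_{16}$, apply Lemma 1 to a faithful 2-dimensional representation and use Lemma 11(1).

Let $\zeta$ be a primitive eighth root of unity, and put
$$g=\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad s=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Let $V$ be the space of $2\times2$ matrices, written as pairs of columns. The formulae
$$c(m_1,m_2)=(gm_2,gm_1),\quad \sigma(m_1,m_2)=(sm_1,sm_2),\quad\tau(m_1,m_2)=(m_1,-m_2)$$
define a representation of $\Gamma$. It is faithful, because the centre $\langle c^4\rangle$ acts by $\pm1$. The central quotient is $\overline\Gamma=D\times\langle\tau\rangle$, where $D=\langle \bar c,\bar\sigma\rangle\cong D_8$.

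The space $\mathbb P(V)$ is the union of $PGL_2$ and the quadric of matrices of rank one. The group $\overline\Gamma$ acts faithfully on the quadric and preserves its rulings. So the quadric contributes $(\mathbb L+1)^2$ to $\{[\mathbb P(V)/\overline\Gamma]\}$.

Let $S$ be the variety of pairs $(\ell_1,\ell_2)$ of distinct lines in $\mathbb C^2$. The group $D$ acts on it by
$$\bar c(\ell_1,\ell_2)=(g\ell_2,g\ell_1),\qquad \bar\sigma(\ell_1,\ell_2)=(s\ell_1,s\ell_2).$$
The group $D$ also acts on $\mathrm{Sym}^2\mathbb C^2$ through $g$ and $s$. So the rank two bundle $\mathcal E=\ell_1^2\oplus\ell_2^2\subset S\times\mathrm{Sym}^2\mathbb C^2$ is $D$-equivariant.

The element $\tau$ acts freely on $PGL_2$. The map $(m_1,m_2)\mapsto[m_1^2+m_2^2]$ identifies $PGL_2/\langle\tau\rangle$, equivariantly, with the complement of the two coordinate sections in $\mathbb P(\mathcal E)$. These sections are exchanged by $\bar c$, and each has stabilizer $D^0=\langle\bar c^2,\bar\sigma\rangle$.

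Apply Lemma 11 to $\mathbb P^1\times\mathbb P^1$ and to its diagonal. This gives $\{[S/D]\}=\mathbb L^2$ and $\{[S/D^0]\}=\mathbb L^2+\mathbb L$. Therefore
$$\{[\mathbb P(V)/\overline\Gamma]\}=(\mathbb L+1)\mathbb L^2-(\mathbb L^2+\mathbb L)+(\mathbb L+1)^2=\mathbb L^3+\mathbb L^2+\mathbb L+1,$$
and Lemma 1 gives $\{B\Gamma\}=1$.

Finally, $V/\Gamma$ is generically a $\mathbb G_m$-torsor over $\mathbb P(V)/\overline\Gamma$. The latter is generically the projective bundle of a vector bundle over the rational surface $S/D$. So $V/\Gamma$ is rational. $\bullet$

**Theorem 13.** *The group $G_0$, of order $2^{10}$, has rational invariants, and*
$$\{BG_0\}=1+\frac{\mathbb L}{(\mathbb L+1)^2}\big(\{BH\}-1\big)\ \ne\ 1 .$$

**Proof.** By Proposition 12 and Corollary 4, the group $\Delta$ has rational invariants, and $\Delta$, $\Delta_0$, $\Delta_1$ and $\Delta_*$ all have class 1. By Proposition 3, $G_0$ has rational invariants.

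Regard $\Omega=\Omega_Q$ and $\Omega'=\Omega'_Q$ as $\Delta$-sets, and put $\delta=[\Omega]-[\Omega']$. A subgroup of $\Delta$ with cyclic image in $Q$ has the same orbit sizes on $\Omega$ as on $\Omega'$. At such a subgroup, $\delta$ has mark 0 and $t_{\Omega'}/t_\Omega$ has mark 1. At a subgroup mapping onto $Q$, the mark of $\delta$ is $-2$, and the mark of $t_{\Omega'}/t_\Omega$ is
$$\frac{(\mathbb L^4-1)(\mathbb L-1)^2}{(\mathbb L^2-1)^3}=1-\frac{2\mathbb L}{(\mathbb L+1)^2}.$$
Hence $t_{\Omega'}/t_\Omega=1+\mathbb L(\mathbb L+1)^{-2}\delta$. Also
$$b_\Delta(\delta)=\{B\Delta_0\}+\{B\Delta_1\}+\{BH\}-\{B\Delta_*\}-2\{B\Delta\}=\{BH\}-1.$$
The formula now follows from Proposition 3. The factor $\mathbb L(\mathbb L+1)^{-2}$ is a unit, and $\{BH\}\ne1$ because $h^{-2}\{BH\}\neq0$ by Proposition 8. $\bullet$

**Theorem 14.** *The groups $G'(p)$ and $G'_0$ have rational invariants and class 1, but do not have the weak Chow Künneth property. That property also fails for $PGL_n$ whenever $n$ is divisible by the cube of a prime. None of these groups has a mixed Tate classifying space.*

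**Proof.** The claims about invariants and classes follow from Corollary 4.

In $G'(p)$, let $E$ be the factor $\mu_p$ indexed by the identity coset of $W/P$. Its centralizer is $C=\mu_p^{\,W/P}\rtimes P$. By Proposition 3, a field of invariants of $C$ is purely transcendental over one of $P$. So $B_0(C)\cong B_0(P)$ is a non-zero $p$-group, and Lemma 6 applies.

For $G'_0$, use the same argument with $\Delta$ and $H$ in place of $W$ and $P$, together with Proposition 8. For $PGL_n$, combine Lemma 6 with Proposition 9. The last sentence holds because (f) implies (d) [15]. $\bullet$

**Corollary 15.** *For every prime $p$, the six properties are not equivalent for finite $p$-groups over $\mathbb C$. The group $G(p)$ satisfies (a) and (b) but not (c). The group $G'(p)$ satisfies (a), (b) and (c), but none of (d), (e) and (f). For $p=2$ the same statements hold for $G_0$ and $G_0'$, of orders $2^{10}$ and $2^9$.*

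**Proof.** Combine Theorems 10, 13 and 14 with the implications recalled in the introduction. $\bullet$

**Remarks.** Several related questions are not settled here.

*The remaining implications:* We do not know whether (b) implies (a), whether (d), (e) and (f) are equivalent, or whether any of these three implies (a) or (c). Lemma 6 suggests a revised form of Totaro's question. Does (d) hold for a finite group as soon as the centralizers of all its elementary abelian subgroups satisfy (b)?

*Connected groups:* Theorem 14 does not decide whether $\{BPGL_n\}=\{PGL_n\}^{-1}$, since $G'(p)$ shows that a motive which is not mixed Tate can have the expected class. Nor does it decide whether $BPGL_n$ is stably rational.

*Small orders:* We do not claim that the orders $2^{10}$ and $2^9$ are least possible. For odd $p$ we have made no attempt to find small examples.
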